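# Global solutions of the Vlasov–Benney and kinetic incompressible Euler equations, and singular limits uniform in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Vlasov–Benney equation and in Brenier's kinetic incompressible Euler equation, the force is one derivative less regular than the unknown. We prove global existence, uniqueness, Landau damping and scattering for both equations on $\mathbb R^d$, $d\ge2$, for small localized Sobolev perturbations of stable equilibria such as the Maxwellian. The estimates are uniform in the Debye length and in Planck's constant. They justify, uniformly for all times, the quasineutral limit for ions and the semiclassical limit of the cubic Schrödinger equation for mixed states.

## 1. Introduction

Consider
$$\partial_tF+v\cdot\nabla_xF-\nabla_x\phi\cdot\nabla_vF=0,\qquad F=\mu(v)+f,\qquad \rho=\int f\,dv,$$
on $\mathbb R^d\times\mathbb R^d$, with one of the following laws.

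* **Vlasov–Benney (VB):** $\phi=\rho$. This is the formal limit $\theta\to0$ of the ionic Vlasov–Poisson system $(1-\theta^2\Delta)\phi=\rho$. It is also the formal limit $\hbar\to0$ of the cubic Schrödinger equation for mixed states, $i\hbar\partial_t\gamma=[-\frac{\hbar^2}2\Delta+\rho_\gamma,\gamma]$.
* **Kinetic incompressible Euler (KIE)** [6]: $\int F\,dv=1$, and $\phi$ is the pressure enforcing this constraint.

### Previous results

Both equations are ill-posed in Sobolev spaces near unstable profiles (Han-Kwan–Nguyen [11], Baradat [2]). Analytic solutions exist for a short time (Grenier [10], Jabin–Nouri [17]).

For VB, Bardos–Besse [3] proved local well-posedness for one-bump data in dimension one. Han-Kwan–Rousset proved local well-posedness and the quasineutral limit for Penrose-stable Sobolev data [13], and later the semiclassical limit [14]. These results allow large data, but hold on a short time interval. I know of no global result for an open set of Sobolev data for either equation. For KIE I know of no local Sobolev theory near the Maxwellian either.

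Global results are known when the interaction is smoothing. Bedrossian–Masmoudi–Mouhot [4] treat $\phi=W*\rho$ with $|\widehat W|\lesssim\langle k\rangle^{-2}$ and $d\ge3$. For a fixed screening length, [12] lowers the regularity and [15] reaches $d=2$. For $d=3$ and $|\widehat W|\lesssim\langle k\rangle^{-2}$, Smith [19] proves a uniform-in-time semiclassical limit at positive density, with rate $(\log\frac1\hbar)^{-1/3}$. Scattering at fixed $\hbar$ is studied in [5, 7, 8, 18].

### Setting

We treat all these models together. Let $d\ge2$, let $\hbar\in[0,1]$, and let $\mu$ be a real Schwartz function. Write $\hat f(k,\eta)=\iint e^{-ik\cdot x-i\eta\cdot v}f\,dx\,dv$. We study
$$\partial_tf+v\cdot\nabla_xf=\Theta_\hbar[\phi](\mu+f),\qquad \hat\phi(t,k)=(\mathcal M\hat f)(t,k,0),\qquad \mathcal M=\sum_{|\beta|\le2}m_\beta(k)\partial_\eta^\beta. \tag{1}$$

Here $\Theta_0[\phi]=\nabla\phi\cdot\nabla_v$. For $\hbar>0$, $\Theta_\hbar[\phi]$ multiplies the Fourier transform in $v$ by $\frac i\hbar[\phi(x+\frac{\hbar\eta}2)-\phi(x-\frac{\hbar\eta}2)]$, so that (1) is the Wigner form of the quantum equation.

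The $m_\beta$ are measurable, with $|m_\beta|\le A$ and $m_\beta(-k)=(-1)^{|\beta|}\overline{m_\beta(k)}$. If $\hbar>0$, we require $m_\beta=0$ for $\beta\ne0$. **No decay in $k$ is assumed.**

Put $S(y)=\frac2\hbar\sin\frac{\hbar y}2$, with $S(y)=y$ if $\hbar=0$, and
$$G(t,k)=\mathcal M\big[S(k\cdot\eta)\hat\mu(\eta)\big]\big|_{\eta=tk}.$$
The Penrose condition is that, for some $\kappa\in(0,1]$,
$$\Big|1+\int_0^\infty e^{-zt}G(t,k)\,dt\Big|\ge\kappa\qquad(\operatorname{Re}z>0,\ k\ne0). \tag{P}$$

The *profile* $g(t,k,\xi)=\hat f(t,k,\xi-tk)$ is the Fourier transform of $f(t,x+tv,v)$. Set $\Lambda=\langle k,\xi\rangle$ and $X_\pm=\nabla_\xi\pm\frac{i\hbar}2k$. Let $X^\gamma$ range over the operators $X_+^\alpha X_-^\beta$ with $|\alpha|,|\beta|\le d$. Define
$$|u|_X^2=\sum_\gamma|X^\gamma u|^2,\qquad \nu_n(u;k)=\big\|\Lambda^n|u|_X\big\|_{L^2_\xi},\qquad \|u\|_n=\|\nu_n\|_{L^2_k},\qquad \|u\|_{n,\infty}=\|\nu_n\|_{L^\infty_k}.$$
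Let $\mathcal H_n$ be the space with norm $\|\cdot\|_n$. For $\hbar=0$ it corresponds to $H^n_{x,v}$ with weight $\langle v\rangle^{2d}$. We fix the exponents
$$\sigma=3d+5,\qquad N=16d+36,$$
which are not optimized.

### New results

**Theorem 1.** Assume (P). There are $\varepsilon_0,C>0$, depending only on $d,\mu,A,\kappa$, with the following property. If $f_0$ is real and
$$\varepsilon:=\|\hat f_0\|_N+\|\hat f_0\|_{\sigma+2,\infty}\le\varepsilon_0,$$
then (1) has a unique global real solution with $f(0)=f_0$ and $g\in C([0,\infty);\mathcal H_{N-1})$. For all $t\geq 0$,
$$\|g(t)\|_{\sigma,\infty}+(1+t)^{-5/8}\|g(t)\|_N\le C\varepsilon. \tag{2}$$
Moreover, for some $g_\infty$,
$$|\hat\phi(t,k)|+|\hat\rho(t,k)|\le C\varepsilon\langle k,tk\rangle^{-\sigma},\qquad \|g(t)-g_\infty\|_1\le C\varepsilon(1+t)^{-d/2}. \tag{3}$$
In particular, $\|\nabla\phi(t)\|_{L^\infty}\le C\varepsilon(1+t)^{-d-1}$.

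Uniformly in $\hbar$, we have
$$\varepsilon\lesssim E(f_0):=\sum_{|\alpha|\le N+2d}\|\langle x\rangle^d\langle v\rangle^{2d}\partial_{x,v}^\alpha f_0\|_{L^2}.$$

**Theorem 2.** Let $(g,\phi)$ and $(\tilde g,\tilde\phi)$ be solutions from Theorem 1 with the same $\mu,A,\kappa$, and with parameters $(\hbar,m_\beta)$ and $(\tilde\hbar,\tilde m_\beta)$. Suppose that $\hbar=\tilde\hbar$ or $\hbar=0$. Using the norms associated with $\hbar$, put
$$\mathfrak d=\|\tilde g(0)-g(0)\|_1+|\tilde\hbar^2-\hbar^2|+\sup_{k,\beta}\langle k\rangle^{-2}|\tilde m_\beta-m_\beta|.$$
Then $\|\nabla\tilde\phi-\nabla\phi\|_{L^2([0,\infty)\times\mathbb R^d)}\le C\mathfrak d$, and
$$\sup_{0\le t\le\infty}\|\tilde g(t)-g(t)\|_0\le\begin{cases}C\mathfrak d,&d\ge3,\\ C\mathfrak d\,\log^{1/2}(2+1/\mathfrak d),&d=2.\end{cases}$$

Call $\mu$ *admissible* if it is nonnegative, radial, Schwartz and of mass one, and if its one-dimensional marginal $\mu_1$ satisfies $\mu_1'(y)<0$ for $y>0$. Normalized Maxwellians and positive-temperature Fermi–Dirac profiles are admissible.

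**Theorem 3.** Let $\mu$ be admissible, and let $E(f_0)$ be small in terms of $\mu$ and $d$.

**(a)** For all $\theta,\hbar\in[0,1]$, equation (1) with $(1-\theta^2\Delta)\phi=\rho$ has a unique global solution $f^{\theta,\hbar}$, and (2)–(3) hold uniformly in $\theta,\hbar$. This includes VB, where $\theta=\hbar=0$. For $d\ge3$,
$$\sup_{t\ge0}\|f^{\theta,\hbar}-f^{0,0}\|_{L^2_{x,v}}\lesssim\theta^2+\hbar^2,\qquad \sup_{t\ge0}\|f^{\theta,\hbar}-f^{\theta,0}\|_{L^2_{x,v}}\lesssim\hbar^2.$$
For $d=2$ these bounds hold with the logarithmic factor of Theorem 2. All of this also holds for $\mu=0$.

**(b)** Suppose that $\int f_0\,dv=0$ and $\operatorname{div}\int vf_0\,dv=0$. Then KIE has a unique global solution with $g\in C([0,\infty);\mathcal H_{N-1})$ and $\nabla\phi(t)\in L^2$. It satisfies (2)–(3).

The two conditions in (b) are forced by the constraint. We make no claim about $d=1$, the torus, or the unscreened Coulomb law.

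### Method

The key idea of [4] is that plasma echoes are weak on $\mathbb R^d$, because only nearly collinear frequencies resonate. Lemma 6 shows that this effect, together with the short duration of a high-frequency echo, controls the echo operator without any smoothing from the interaction.

The argument of [4] also uses smoothing to propagate one more derivative of the profile than of the density. We replace that step by a decreasing Fourier weight (Lemma 7). The weight is of order one on frequencies that are still approaching the resonant set $\{\xi=tk\}$, and it is small where echoes deposit energy. Its time derivative controls the flux into the resonant set.

This weight is related to Alinhac's ghost weight [1], Doi's escape functions [9], and the commutator method of Jabin–Lin–Tadmor [16]. The gain of a derivative by averaging on short time intervals is due to [13]. Two-sided weights like $X_\pm$ appear in [7, 14].

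## 2. Elementary estimates

Until Section 6, potentials are identified with their Fourier transforms. A potential $a$ is *real* if $a(-\ell)=\overline{a(\ell)}$. Implicit constants depend only on $d,\mu,A,\kappa$ and on fixed exponents. Write
$$\tau=1+t,\qquad\eta=\xi-tk,\qquad\lambda_\ell=\langle\ell,t\ell\rangle,\qquad a^\sharp(\ell)=\langle\hbar\ell\rangle^d|a(\ell)|.$$
Until Section 6, a prime denotes evaluation at $(k',\xi')=(k-\ell,\xi-t\ell)$. This shift preserves $\eta$. We have
$$\langle\eta\rangle\lesssim\tau\Lambda',\qquad \tau|\ell|\lesssim\lambda_\ell,\qquad|\Lambda-\Lambda'|\le\lambda_\ell,\qquad \int\Lambda'^{-j}d\ell\lesssim\tau^{-d}\quad(j>d). \tag{4}$$
For the last bound, use $\langle k-\ell\rangle$ if $t\le1$ and $\langle\xi-t\ell\rangle$ if $t\ge1$. By Cauchy–Schwarz it implies
$$\Big\|\int p(\ell)H'\,d\ell\Big\|_{L^2_{k,\xi}}\lesssim\tau^{-d/2}\|p\|_{L^2}\|\Lambda^dH\|_{L^2}. \tag{5}$$
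Note also that $\|u\|_n\lesssim\|u\|_{n+d,\infty}$.

Letting $\mathcal M$ act in $\xi$, equation (1) becomes
$$\partial_tg=\mathcal L\phi+T_\phi g,\qquad\phi(t,k)=(\mathcal Mg)(t,k,tk), \tag{6}$$
where
$$\mathcal La=-a(k)S(k\cdot\eta)\hat\mu(\eta),\qquad T_au=-(2\pi)^{-d}\int a(\ell)S(\ell\cdot\eta)\,u'\,d\ell.$$
Since $S$ is odd, $T_a$ is skew-symmetric on $L^2_{k,\xi}$ when $a$ is real.

Define
$$[u]=\langle\hbar k\rangle^d|u|\quad\text{if }\hbar>0,\qquad [u]=\sum_{|\beta|\le2}|\partial_\xi^\beta u|\quad\text{if }\hbar=0.$$
In both cases $\langle\hbar k\rangle^d|\mathcal Mu|\lesssim[u]$.

**Lemma 4.** For every $j$, the following pointwise bounds hold:
$$|X^\gamma T_au-T_aX^\gamma u|\lesssim\int|\ell|a^\sharp|u|_X'\,d\ell,\qquad |\mathcal La|_X\lesssim|k|a^\sharp(k)\langle\eta\rangle^{-j}, \tag{7}$$
$$|T_au|_X\lesssim\int|\ell|\langle\eta\rangle a^\sharp|u|_X'\,d\ell,\qquad [T_au]\lesssim\int|\ell|\langle\eta\rangle a^\sharp[u]'\,d\ell, \tag{8}$$
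$$[u]^2(k,\xi)\lesssim\int_{|y|\le1/12}|u|_X^2(k,\xi+y)\,dy. \tag{9}$$
Consequently, for every $\xi_0$ and every unit vector $e$,
$$\Lambda^n[u]\lesssim\nu_n(u;k),\qquad\int_{\mathbb R}(\Lambda^n[u])^2(k,\xi_0+re)\,dr\lesssim\nu_n(u;k)^2. \tag{10}$$

*Proof.* For $\hbar=0$, use the Leibniz rule and the embedding $H^{2d}\subset C^2$ on a ball.

For $\hbar>0$, put $e_\pm=e^{\pm i\hbar\ell\cdot\eta/2}$. Direct differentiation gives
$$X_+^\alpha X_-^\beta\big(S(\ell\cdot\eta)u'\big)=\frac{e_+\big((X_++i\hbar\ell)^\alpha X_-^\beta u\big)'-e_-\big(X_+^\alpha(X_--i\hbar\ell)^\beta u\big)'}{i\hbar}.$$
The terms with no factor $\hbar\ell$ add up to $S(\ell\cdot\eta)(X^\gamma u)'$. The others are $O(|\ell|\langle\hbar\ell\rangle^{d-1}|u|_X')$. This proves the first bound in (7). The same identity with $\ell=k$ and $u'=\hat\mu(\eta)$ proves the second. Then (8) follows from $|S(y)|\le|y|$ and $\langle\hbar k\rangle\lesssim\langle\hbar\ell\rangle\langle\hbar k'\rangle$.

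For (9), multiply $u$ by a smooth cutoff $\chi$ that equals $1$ at $\xi$ and is supported in the indicated ball. Then $|\chi u|_X\lesssim|u|_X$. In the variable $v$ dual to $\xi$, the operator $X_\pm$ is multiplication by $-i(v\mp\hbar k/2)$. Now apply Fourier inversion, Cauchy–Schwarz, and
$$\int\langle v+\hbar k/2\rangle^{-2d}\langle v-\hbar k/2\rangle^{-2d}dv\lesssim\langle\hbar k\rangle^{-2d}.$$
Finally, (10) follows from (9), because $\Lambda$ varies by a bounded factor on unit balls. ∎

**Lemma 5.** Fix $k\ne0$ and an integer $n\ge0$. If $\psi(t)+\int_0^tG(t-s,k)\psi(s)\,ds=H(t)$ on $[0,T]$, then
$$\|\lambda_k^n\psi\|_{L^2(0,T)}\lesssim\|\lambda_k^nH\|_{L^2(0,T)}.$$

*Proof.* This is the usual Penrose estimate, as in [4]. Extend $H$ by zero and solve on $[0,\infty)$. For large $\operatorname{Re}z$, the Laplace transform of $\psi$ is that of $H$ divided by the function in (P). The Paley–Wiener theorem gives the case $n=0$.

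For every $j$ we have $|G(t,k)|\lesssim|k|\langle tk\rangle^{-j}$. Also,
$$|\lambda_k(t)^n-\lambda_k(s)^n|\lesssim\lambda_k(s)^{n-1}\langle(t-s)k\rangle^n.$$
By Young's inequality, $\lambda_k^n\psi$ therefore solves the same equation with right side $\lambda_k^nH$, up to an error of $L^2$ norm $O(\|\lambda_k^{n-1}\psi\|_{L^2})$. Induct on $n$. ∎

## 3. The echo kernel and the weight

**Lemma 6.** For $d\ge2$, the kernel
$$\mathcal K(t,k;s,\ell)=\mathbf 1_{s\le t}\,\frac{|k|^{1/2}|\ell|^{1/2}(1+s)}{\langle k-\ell,\,tk-s\ell\rangle^{d+4}}$$
defines a bounded operator on $L^2([0,\infty)\times\mathbb R^d)$.

*Proof.* We use Schur's test. Put $\Gamma=\langle k-\ell,tk-s\ell\rangle$. The identities
$$(t-s)k=(tk-s\ell)-s(k-\ell),\qquad(t-s)\ell=(tk-s\ell)-t(k-\ell)$$
show that
$$\Gamma\ge|k|\frac{t-s}{1+s},\qquad\Gamma\ge|\ell|\frac{t-s}{1+t}.$$

Fix $(t,k)$. Use $|\ell|^{1/2}\lesssim\langle k\rangle^{1/2}\Gamma$ and $\int\Gamma^{-d-1}d\ell\lesssim(1+s)^{-d}\le(1+s)^{-2}$. With $y=(t-s)/(1+s)$, we get
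$$\iint\mathcal K\,d\ell\,ds\lesssim|k|^{1/2}\langle k\rangle^{1/2}\int_0^\infty\frac{dy}{(1+y)\langle|k|y\rangle^2}\lesssim1.$$
In the last step, bound $(1+y)^{-1}$ by $1$ if $|k|\ge1$, and by $y^{-1/2}$ if $|k|\le1$.

Fix $(s,\ell)$. Use $|k|^{1/2}|\ell|^{1/2}\lesssim\langle\ell\rangle\Gamma$ and $\int\Gamma^{-d-1}dk\lesssim(1+t)^{-2}$. With $y=(t-s)/(1+t)$, we have $dy=(1+s)(1+t)^{-2}dt$. Hence
$$\iint\mathcal K\,dk\,dt\lesssim\langle\ell\rangle\int_0^1\langle|\ell|y\rangle^{-2}dy\lesssim1.\qquad∎$$

Let $K\ge1$ be a parameter. **Implicit constants do not depend on $K$** until it is fixed at the end of Section 4. Define
$$L(t)=K\tau^{5/4},\qquad q=\frac{|\xi|-t|k|}{L+|\eta|},\qquad w=\Big(q-\frac14\Big)_++\frac{3+q}{KL},\qquad\omega=-\partial_tw.$$
The function $w$ is locally Lipschitz, and the derivative is taken at fixed $(k,\xi)$.

**Lemma 7.** Almost everywhere, $\omega>0$ and the following hold.

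* **(W1)** $2/(KL)\le w\le5$.
* **(W2)** $|\eta|\,|w-w'|\le4t|\ell|$.
* **(W3)** $w\lesssim K^{-1/2}\,\omega^{1/2}\langle k\rangle^{-1/2}\langle\eta/\tau\rangle^3$.
* **(W4)** If $\eta=rk/|k|+y$ with $L\le r\le2L$ and $|y|\le1/12$, then $\omega\gtrsim(|k|+\dot L)/L$.

*Proof.* The triangle inequality gives $|q|\le|\eta|/(L+|\eta|)<1$, and (W1) follows. The shift to $(k',\xi')$ fixes the denominator of $q$ and changes its numerator by at most $2t|\ell|$. This gives (W2).

Since $|\partial_t|\eta||\le|k|$ and $1-|q|\ge L/(L+|\eta|)$,
$$-\partial_tq=\frac{|k|+q\,\partial_t|\eta|+q\dot L}{L+|\eta|}\ge\frac{L|k|}{(L+|\eta|)^2}+\frac{q\dot L}{L+|\eta|}.$$
Consequently,
$$-\partial_t\frac{3+q}{KL}\ge\frac{2\dot L}{KL^2}+\frac{|k|}{K(L+|\eta|)^2}-\frac{\dot L}{KL^2}.$$
Adding the contribution of $(q-\frac14)_+$ gives
$$\omega\ge\frac{|k|+\dot L}{(L+|\eta|)^2}\Big(\frac1K+\frac L4\mathbf 1_{q>1/4}\Big). \tag{11}$$

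Note that $|k|+\dot L\ge\langle k\rangle$. If $q\le1/4$, then $w\le4/(KL)$, so
$$w\,\omega^{-1/2}\langle k\rangle^{1/2}\lesssim K^{-1/2}(1+|\eta|/L).$$
If $q>1/4$, then $|\eta|>L/3$, so
$$w\,\omega^{-1/2}\langle k\rangle^{1/2}\lesssim|\eta|L^{-1/2}\lesssim|\eta|^3L^{-5/2}\le K^{-5/2}(|\eta|/\tau)^3.$$
This proves (W3).

In (W4), at $y=0$ we have $q=r/(L+r)\ge1/2$. Since $|\nabla_\xi q|\le2$, it follows that $q\ge1/3$ for $|y|\le1/12$. Now apply (11), using $L+|\eta|\le4L$. ∎

## 4. An estimate without loss of derivatives

For a potential on $[0,T]$, put
$$\|\psi\|_{Z_n}=\big\||k|^{1/2}\lambda_k^n\psi^\sharp\big\|_{L^2([0,T]\times\mathbb R^d)}.$$
The next proposition is used both for solutions and for differences of solutions.

**Proposition 8.** There is $\delta>0$, depending only on $d,\mu,A,\kappa$, with the following property. Suppose that on $[0,T]$,
$$\partial_tu=\mathcal L\psi+Q+R,\qquad\psi(t,k)=(\mathcal Mu)(t,k,tk)+J(t,k),$$
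and that one of the following holds:

1. $n=N$ and $Q=T_\psi u$. In this case set $a=\psi$ and $b=u$.
2. $n=1$ and $Q=T_au+T_\psi b$.

Assume that $a$ is real and that
$$\int|\ell|\lambda_\ell a^\sharp\,d\ell\le\delta\tau^{-3},\qquad\|b(t)\|_{\sigma,\infty}\le\delta. \tag{12}$$
Assume also, qualitatively, that $\|u\|_{n+1}$ and $\|\lambda_k^{n+1}J^\sharp\|_{L^2_k}$ are bounded on $[0,T]$. Then, uniformly in $T$,
$$\sup_{[0,T]}\tau^{-5/8}\|u\|_n+\|\psi\|_{Z_n}\lesssim I:=\|u(0)\|_n+\int_0^T\|R\|_n\,dt+\|J\|_{Z_n}.$$

*Proof.* Set
$$U=(\Lambda^nX^\gamma u)_\gamma,\qquad p=|k|^{1/2}\lambda_k^n\psi^\sharp,\qquad P=\|p\|_{L^2_{t,k}}.$$
By (10), the qualitative assumptions make $P$ finite, and they justify the energy identity below. We will take $\delta\le K^{-2}$.

In both cases,
$$\Lambda^n[Q]\lesssim\int|\ell|\langle\eta\rangle\Big(\lambda_\ell a^\sharp\Lambda'^n[u]'+\lambda_\ell^n\psi^\sharp\Lambda'[b]'\Big)d\ell, \tag{13}$$
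$$|\Lambda^nX^\gamma Q-T_aU_\gamma|\lesssim\tau\int|\ell|\Big(\lambda_\ell a^\sharp|U|'+\lambda_\ell^n\psi^\sharp\Lambda'^2|b|_X'\Big)d\ell. \tag{14}$$
These follow from (4), (7) and (8). In case 1, use $\Lambda^N\lesssim\Lambda'^N+\lambda_\ell^N$ and $|\Lambda^N-\Lambda'^N|\lesssim\lambda_\ell\Lambda'^{N-1}+\lambda_\ell^N$. In case 2, use $\Lambda\lesssim\lambda_\ell\Lambda'$ and $|\Lambda-\Lambda'|\le\lambda_\ell$.

**Step 1: the weighted energy.** Put
$$\mathcal E=\iint w|U|^2,\qquad\mathcal D=\iint\omega|U|^2,\qquad Y^2=\sup_{[0,T]}\mathcal E+\int_0^T\mathcal D\,dt.$$
By (W1),
$$\|u\|_n=\|U\|_{L^2}\le K\tau^{5/8}\mathcal E^{1/2}. \tag{15}$$
We estimate each contribution to $\dot{\mathcal E}+\mathcal D=2\operatorname{Re}\iint w\,\overline U\cdot\partial_tU$.

*The term $T_aU$.* Exchange $(k,\xi)$ and $(k',\xi')$, and use skew-symmetry and (W2):
$$\Big|2\operatorname{Re}\iint w\,\overline U\cdot T_aU\Big|\lesssim\iiint|a||\ell||\eta||w-w'||U||U|'\lesssim\delta\tau^{-3}\|U\|_{L^2}^2\lesssim\tau^{-7/4}\mathcal E.$$

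*The first term in (14).* By (12) and (15), it contributes at most
$$C\delta\tau^{-2}\mathcal E^{1/2}\|U\|_{L^2}\lesssim\tau^{-11/8}\mathcal E.$$

*The second term in (14).* Use (W3), together with $\langle\eta/\tau\rangle\lesssim\Lambda'$ and $|\ell|^{1/2}\lesssim\langle k\rangle^{1/2}\Lambda'$. By (5), the contribution is at most
$$CK^{-1/2}\mathcal D^{1/2}\,\tau\Big\|\int p(t,\ell)\Lambda'^6|b|_X'\,d\ell\Big\|_{L^2}\lesssim K^{-1/2}\mathcal D^{1/2}\,\tau^{1-d/2}\|p(t)\|_{L^2}\|b\|_{d+6}.$$
This is $O(K^{-1/2}\mathcal D^{1/2}\|p(t)\|_{L^2})$, because $d\ge2$ and $\sigma\ge2d+6$.

*The linear term.* By (7) and $\Lambda\lesssim\lambda_k\langle\eta\rangle$, we have $\Lambda^n|\mathcal L\psi|_X\lesssim|k|^{1/2}p\,\langle\eta\rangle^{-d-3}$. By (W3), this term also contributes $O(K^{-1/2}\mathcal D^{1/2}\|p(t)\|_{L^2})$.

Adding the contribution of $R$, we obtain
$$\dot{\mathcal E}+\tfrac12\mathcal D\lesssim\tau^{-11/8}\mathcal E+K^{-1}\|p(t)\|_{L^2}^2+\mathcal E^{1/2}\|R\|_n.$$
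Gronwall's inequality gives
$$Y\lesssim I+K^{-1/2}P. \tag{16}$$

**Step 2: the potential.** Fix $(t,k)$ with $k\ne0$. For $0\le s\le t$, define
$$r=|k|(t-s),\qquad\zeta(s)=\min\{1,(2-r/L(s))_+\},\qquad y(s)=(\mathcal Mu)(s,k,tk).$$
Then $\zeta(t)=1$, and
$$0\le\dot\zeta\le2\,\frac{|k|+\dot L}{L}\mathbf 1_{L\le r\le2L},\qquad\int_0^t\dot\zeta\,ds\le1.$$
The equation for $u$ gives
$$\dot y(s)=-G(t-s,k)\psi(s,k)+\mathcal M(Q+R)(s,k,tk).$$
Integrating $\partial_s(\zeta y)$ over $[0,t]$, we find
$$\begin{aligned}\psi+\int_0^tG(t-s,k)\psi(s,k)\,ds={}&\Big(J+\zeta(0)y(0)+\int_0^t\zeta\,\mathcal MR\,ds\Big)+\int_0^t\dot\zeta\,y\,ds\\&+\int_0^t(1-\zeta)G(t-s,k)\psi(s,k)\,ds+\int_0^t\zeta\,\mathcal MQ\,ds.\end{aligned}$$
Call the four terms on the right $H_1,\dots,H_4$. Lemma 5 gives $P\lesssim\sum_i\|H_i\|_{Z_n}$.

For any function $V(k,\xi)$ and any fixed $\ell,\xi_0$, the trace bound in (10) gives
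$$\iint|k|\,(\Lambda^n[V])^2(k-\ell,tk-\xi_0)\,dt\,dk\lesssim\|V\|_n^2. \tag{17}$$

*The term $H_1$.* By (17) and Minkowski's inequality, $\|H_1\|_{Z_n}\lesssim I$.

*The term $H_2$.* Cauchy–Schwarz gives $|H_2|^2\le\int\dot\zeta|y|^2ds$. Change variables from $t$ to $r$, and then apply (9) and (W4):
$$\|H_2\|_{Z_n}^2\lesssim\int_0^T\!\!\int\frac{|k|+\dot L(s)}{L(s)}\int_{L(s)}^{2L(s)}(\Lambda^n[u])^2\Big(s,k,sk+r\frac k{|k|}\Big)dr\,dk\,ds\lesssim\int_0^T\mathcal D\,ds\le Y^2.$$

*The term $H_3$.* On the support of $1-\zeta$ we have $r\ge K$. Since $\lambda_k(t)\lesssim\lambda_k(s)\langle r\rangle$,
$$|k|^{1/2}\lambda_k^nH_3^\sharp\lesssim\int_0^t\mathbf 1_{r\ge K}|k|\langle r\rangle^{-2}p(s,k)\,ds.$$
Young's inequality gives $\|H_3\|_{Z_n}\lesssim K^{-1}P$.

*The term $H_4$.* Apply (13) at time $s$ and at $\xi=tk$, where $|\eta|=r$. In the first term of (13), use $\langle\eta\rangle\lesssim L(s)$ on the support of $\zeta$. By Minkowski's inequality, (17), (12) and (15), its contribution is at most
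$$C\int_0^TL(s)\,\delta(1+s)^{-3}\|u(s)\|_n\,ds\lesssim\delta K^2Y\int_0^\infty(1+s)^{\frac54-3+\frac58}ds\lesssim Y.$$
In the second term of (13), use $\langle\eta\rangle\lesssim(1+s)\Lambda'$ and $[b]\lesssim\delta\Lambda^{-\sigma}$. Since $\sigma-2\ge d+4$, its contribution to $|k|^{1/2}\lambda_k^nH_4^\sharp$ is at most
$$C\delta\iint\mathcal K(t,k;s,\ell)\,p(s,\ell)\,d\ell\,ds.$$
By Lemma 6, this has $L^2$ norm $O(\delta P)$.

**Step 3: conclusion.** Combining these bounds with (16),
$$P\lesssim I+Y+(K^{-1}+\delta)P\lesssim I+K^{-1/2}P.$$
Fix $K$ large enough to absorb the last term, and set $\delta=K^{-2}$. Then $P+Y\lesssim I$, and (15) finishes the proof. ∎

## 5. Proofs of Theorems 1 and 2

### 5.1. The a priori bound

Let $g$ solve (6) on $[0,T]$, with all its norms finite and with data of size $O(\varepsilon)$. Put
$$B=\sup_{[0,T]}\big(\|g\|_{\sigma,\infty}+\tau^{-5/8}\|g\|_N\big).$$
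We claim that there is $c>0$ such that
$$B\le c\quad\Longrightarrow\quad B\lesssim\varepsilon+B^2. \tag{18}$$

By (10), $\lambda_\ell^j\phi^\sharp(\ell)\lesssim\nu_j(g;\ell)$ for every $j$. In particular,
$$\phi^\sharp\lesssim B\lambda_\ell^{-\sigma},\qquad\int|\ell|\lambda_\ell\phi^\sharp\,d\ell\lesssim B\tau^{-d-1}. \tag{19}$$
For $c$ small, case 1 of Proposition 8 applies and gives $\|g\|_N\lesssim\varepsilon\tau^{5/8}$.

For the low norm, let $j=\sigma+d+4=N/4$ and write $\nu_j(k)=\nu_j(g;k)$. By (8) and (4),
$$\nu_{\sigma+2}(T_\phi g;k)\lesssim\int\lambda_\ell^{\sigma+3}\phi^\sharp(\ell)\,\nu_{\sigma+3}(k-\ell)\,d\ell\lesssim\int\lambda_\ell^{-d-1}\nu_j(\ell)\,\nu_j(k-\ell)\,d\ell.$$
Hölder's inequality gives $\nu_j\le\nu_0^{3/4}\nu_N^{1/4}$, so $\|\nu_j\|_{L^8}\le B\tau^{5/32}$. Also $\|\lambda_\ell^{-d-1}\|_{L^{4/3}}\lesssim\tau^{-3d/4}\le\tau^{-3/2}$. Hence
$$\|T_\phi g\|_{\sigma+2,\infty}\lesssim B^2\tau^{-19/16}.$$
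It follows that $g_1(t):=g(0)+\int_0^tT_\phi g\,ds$ satisfies $\|g_1\|_{\sigma+2,\infty}\lesssim\varepsilon+B^2$.

By (6), $\phi$ solves the equation of Lemma 5 with $H=(\mathcal Mg_1)(t,k,tk)$. By (10), $H^\sharp\lesssim(\varepsilon+B^2)\lambda_k^{-\sigma-2}$. Since $\int_0^\infty|k|\lambda_k^{-2}dt\lesssim1$, Lemma 5 gives
$$\sup_k\int_0^T|k|\lambda_k^{2\sigma+2}(\phi^\sharp)^2\,dt\lesssim(\varepsilon+B^2)^2.$$
By (7) and Cauchy–Schwarz,
$$\nu_\sigma(g-g_1;k)\le\int_0^T\nu_\sigma(\mathcal L\phi;k)\,dt\lesssim\int_0^T|k|\lambda_k^\sigma\phi^\sharp\,dt\lesssim\varepsilon+B^2.$$
This proves (18).

### 5.2. Decay and scattering

Let $g$ be any solution satisfying (2). The first bound in (3) follows from (10). By (7), (8) and (19),
$$\|\partial_tg\|_1\lesssim\big\||k|\lambda_k\phi^\sharp\big\|_{L^2}+\tau\|g\|_2\int|\ell|\lambda_\ell\phi^\sharp\,d\ell\lesssim\varepsilon\tau^{-1-d/2}+\varepsilon^2\tau^{-d}.$$
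Since $d\ge1+d/2$, integrating in time gives the second bound in (3).

### 5.3. Stability

We prove Theorem 2 for any two solutions satisfying (2). Let $u=\tilde g-g$ and $\psi=\tilde\phi-\phi$. They satisfy case 2 of Proposition 8 with $a=\tilde\phi$, $b=g$, and
$$R=(\tilde{\mathcal L}-\mathcal L)\tilde\phi+(\tilde T_{\tilde\phi}-T_{\tilde\phi})\tilde g,\qquad J=\big((\tilde{\mathcal M}-\mathcal M)\tilde g\big)(t,k,tk).$$
Condition (12) follows from (2) and (19), because $\hbar\le\tilde\hbar$.

Passing from the operators $X^\gamma$ for $\tilde\hbar$ to those for $\hbar=0$ costs at most a factor $\langle k\rangle^{2d}$. So in either case $\|\tilde g\|_{d+5,\infty}\lesssim1$ in the norms associated with $\hbar$. By (10), $J^\sharp\lesssim\mathfrak d\,\lambda_k^{-d-3}$, and therefore $\|J\|_{Z_1}\lesssim\mathfrak d$.

The term $R$ vanishes unless $\hbar=0<\tilde\hbar$. In that case Taylor's formula gives
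$$\big|\partial_\xi^\beta\big(\tilde S(\ell\cdot\eta)-\ell\cdot\eta\big)\big|\lesssim\tilde\hbar^2|\ell|^3\langle\ell\rangle^{2d}\langle\eta\rangle^3\qquad(|\beta|\le2d).$$
Using (4) and $|\tilde\phi|\lesssim\lambda_\ell^{-3d-5}$, we obtain
$$\|R\|_1\lesssim\tilde\hbar^2\Big(\big\||k|^3\lambda_k^{2d+1}\tilde\phi\big\|_{L^2}+\big\|\lambda_\ell^{2d+4}\tilde\phi\big\|_{L^1}\|\tilde g\|_4\Big)\lesssim\tilde\hbar^2\tau^{-2}.$$
Proposition 8 now gives, on $[0,\infty)$,
$$\sup_t\tau^{-5/8}\|u\|_1+\|\psi\|_{Z_1}\lesssim\mathfrak d. \tag{20}$$
This contains the asserted bound on the difference of the forces.

To remove the growth in time, integrate the equation for $u$ in $\mathcal H_0$. By (7), Cauchy–Schwarz, and $\int_{\mathbb R}|k|\langle\xi-sk\rangle^{-d-1}ds\lesssim1$,
$$\Big\|\int_0^t\mathcal L\psi\,ds\Big\|_0\lesssim\|\psi\|_{Z_0}\lesssim\mathfrak d.$$
By (8), (19) and (20),
$$\|T_{\tilde\phi}u\|_0\lesssim\tau^{-2}\|u\|_1\lesssim\mathfrak d\,\tau^{-11/8}.$$
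By (8) and (5),
$$\|T_\psi g\|_0\lesssim\tau^{1-d/2}\big\||\ell|\psi^\sharp\big\|_{L^2}\|g\|_{d+1}\lesssim\tau^{(1-d)/2}\big\||\ell|^{1/2}\lambda_\ell\psi^\sharp\big\|_{L^2}.$$
Together with the bound on $R$, these give
$$\|u(t)\|_0\lesssim\mathfrak d\Big(1+\int_0^t(1+s)^{1-d}ds\Big)^{1/2}.$$
This proves the claim for $d\ge3$. For $d=2$, use it up to time $1/\mathfrak d$. For $t\geq 1/\mathfrak d$, we use $\|u(t)-u(1/\mathfrak d)\|_0\lesssim\mathfrak d$. This follows from the calculation in §5.2, which holds equally with $\|\cdot\|_{2d}$ in place of $\|\cdot\|_1$ because $\sigma=3d+5$, and so covers the change of norms for $\tilde g$. ∎

### 5.4. Existence

For $M\ge1$, replace $m_\beta$ by $m_\beta\mathbf 1_{|k|\le M}$. Replace $\hat f_0$ by $\chi(\Lambda/M)\hat f_0$, where $\chi$ is a smooth compactly supported cutoff equal to one near zero. Condition (P) is preserved, and the data still have size $O(\varepsilon)$.

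The truncated problem loses no derivatives. Let $a$ be a real potential supported in $|\ell|\le M$. The linear equation $\partial_tg=\mathcal La+T_ag$ is a transport equation with smooth bounded force if $\hbar=0$, and it has a bounded generator if $\hbar>0$. Skew-symmetry, (4) and (7) give
$$\frac d{dt}\|g\|_n\le C_{n,M,t}\|a\|_{L^2}(1+\|g\|_n).$$
For two such potentials and the corresponding solutions,
$$\frac d{dt}\|g-\tilde g\|_0\le C_{M,t}\Big(\|a\|_{L^2}\|g-\tilde g\|_0+\|a-\tilde a\|_{L^2}(1+\|\tilde g\|_1)\Big).$$
The potential generated by $g$ satisfies $\|\phi\|_{L^2}\lesssim\|g\|_0$. Picard iteration therefore gives a local solution that is continuous in every $\mathcal H_n$. It continues as long as $\|g\|_0$ stays bounded.

Moreover,
$$\nu_n(\partial_tg;k)\le C_{n,M,t}\big(\nu_0(g;k)+\|g\|_0\|g\|_{n+1}\big).$$
By Gronwall's inequality, the norms $\|g\|_{n,\infty}$ are finite and continuous in time. For $\varepsilon_0$ small, (18) and a continuity argument show that the truncated solutions are global and satisfy (2) uniformly in $M$.

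By (20), they form a Cauchy family in $C([0,T];\mathcal H_1)$ as $M\to\infty$, for every $T$. By interpolation they converge in $C([0,T];\mathcal H_{N-1})$. The limit solves (6), and it satisfies (2) by lower semicontinuity. Section 5.2 gives (3).

### 5.5. Uniqueness

Let $\tilde g\in C([0,T];\mathcal H_{N-1})$ be another real solution, with no smallness assumed. Suppose it agrees with $g$ on $[0,t_0]$, where $0\le t_0<T$. By (10),
$$\int|\ell|\lambda_\ell(\tilde\phi-\phi)^\sharp\,d\ell\lesssim\|\tilde g-g\|_{d+2}.$$
Hence (12) holds for $a=\tilde\phi$ and $b=g$ on a slightly longer interval. Case 2 of Proposition 8, with $I=0$, shows that $\tilde g=g$ there. Thus the solutions agree on $[0,T]$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

### 6.1. The response function

For $c\ge0$ and $\operatorname{Re}z\ge0$, put
$$\chi_c(z)=\int_0^\infty e^{-zr}\,\frac{\sin cr}{c}\,\hat\mu_1(r)\,dr,$$
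where $\sin(cr)/c$ means $r$ if $c=0$. This function is continuous in $(c,z)$. It is $O(1/c)$, and an integration by parts shows that it is $O(1/|z|)$ uniformly in $c$.

The classical Penrose argument shows that
$$\chi_c(z)\notin(-\infty,0]. \tag{21}$$
To see this, let $n_c(y)=(\mu_1(y+c)-\mu_1(y-c))/(2c)$, with $n_0=\mu_1'$. This function is odd, and it is negative for $y>0$. For $\operatorname{Re}z>0$,
$$\chi_c(z)=-i\int\frac{n_c(y)}{z+iy}\,dy=\int\frac{-y\,n_c(y)}{z^2+y^2}\,dy.$$
This is positive if $z$ is real, and it is nonreal otherwise. Letting $z\downarrow0$ gives $\chi_c(0)>0$. For real $y\ne0$, the Plemelj formula gives $\operatorname{Im}\chi_c(iy)=\pi n_c(y)\ne0$. This proves (21).

### 6.2. Part (a)

Take $\mathcal M=m(k)=(1+\theta^2|k|^2)^{-1}$. At the Laplace variable $|k|z$, the function in (P) equals
$$1+m(k)\chi_{\hbar|k|/2}(z).$$
By (21), the decay of $\chi_c(z)$ at infinity, and compactness, $|1+m\chi_c(z)|$ is bounded below uniformly for $m\in[0,1]$, $c\ge0$ and $\operatorname{Re}z\ge0$. Thus (P) holds uniformly in $\theta$ and $\hbar$. If $\mu=0$, it holds with $\kappa=1$.

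Since $|m(k)-1|\le\theta^2|k|^2$, Theorems 1 and 2 give (a).

### 6.3. Part (b)

Let $j=\int vf\,dv$ and $\Pi=\int v\otimes v\,f\,dv$. The usual pressure law for KIE is $-\Delta\phi=\nabla^2:\Pi$. Its dispersion function vanishes at $z=0$, so it does not satisfy (P). We add terms that vanish when the constraint holds. Take $\hbar=0$ and
$$\mathcal M=\Big(1+\frac k{|k|}\cdot\nabla_\eta\Big)^2.$$
With $|D|=\sqrt{-\Delta}$, this is the law
$$-\Delta\phi=\nabla^2:\Pi-2|D|\operatorname{div}j+|D|^2\rho. \tag{22}$$

The function $r\hat\mu_1(r)$ vanishes at $0$ and has derivative $1$ there. Hence, at the Laplace variable $|k|z$, the function in (P) equals
$$1+\int_0^\infty e^{-zr}(1+\partial_r)^2\big(r\hat\mu_1(r)\big)\,dr=(1+z)^2\chi_0(z).$$
By (21), the right side has no zero in $\operatorname{Re}z\ge0$. The left side tends to $1$ at infinity. Thus (P) holds, and Theorem 1 gives a global solution with the law (22).

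It remains to check the constraint. The moment equations are
$$\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}\Pi=-(1+\rho)\nabla\phi.$$
Together with (22), they give
$$(\partial_t+|D|)^2\rho=\operatorname{div}(\rho\nabla\phi).$$
The assumptions on $f_0$ say that $\rho(0)=\partial_t\rho(0)=0$. Therefore
$$\hat\rho(t,k)=\int_0^t(t-s)e^{-|k|(t-s)}\,ik\cdot\widehat{\rho\nabla\phi}(s,k)\,ds.$$
Since $re^{-r}\le1$,
$$\|\rho(t)\|_{L^2}\le\int_0^t\|\nabla\phi(s)\|_{L^\infty}\|\rho(s)\|_{L^2}\,ds.$$
Gronwall's inequality gives $\rho\equiv0$, so $F=\mu+f$ solves KIE.

Conversely, any solution of KIE in the stated class has $\rho=0$, $\operatorname{div}j=0$ and $-\Delta\phi=\nabla^2:\Pi$. It therefore satisfies (22), and uniqueness follows from Theorem 1. ∎
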